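# Uniform stability of spherical symmetry for wave maps in the energy space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider wave maps from $\mathbb R^{1+2}$ into an arbitrary compact manifold. For every $E$ there is $\varepsilon(E)>0$ such that smooth data of energy at most $E$, within $\varepsilon(E)$ of radial data in the energy norm, generate a global scattering solution. Its scattering norm is bounded in terms of $E$, and its distance from the radial class grows at most by a factor depending on $E$. Each smooth, compactly supported radial wave map is moreover Lipschitz stable for all time under $H^1\times L^2$ perturbations.

## 1. Introduction

Let $N\subset\mathbb R^m$ be a smooth compact submanifold without boundary. Let $A$ be its second fundamental form, $Q(y)$ the orthogonal projection onto $T_yN$, and $\Pi$ the nearest-point projection onto $N$. We extend $A$ and $Q$ smoothly to $\mathbb R^m$, so that $A(y)$ is symmetric and normal-valued for $y\in N$. Write $\Box=\partial_t^2-\Delta$ and $\partial=(\partial_t,\nabla)$. A wave map is a solution $\phi:I\times\mathbb R^2\to N$ of
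$$\Box\phi=A(\phi)(\phi_t,\phi_t)-\sum_{i=1,2}A(\phi)(\partial_i\phi,\partial_i\phi).$$
Its energy $\|\partial\phi(t)\|_{L^2}^2$ is conserved. Data and solutions are *classical* if they are smooth and $\partial\phi$ has compact support in $x$.

Let $\langle f\rangle=\frac1{2\pi}\int_0^{2\pi}f\,d\theta$ be the angular mean, and put
$$\bar\phi=\langle\phi\rangle,\qquad \alpha(t)=\|\partial(\phi-\bar\phi)(t)\|_{L^2(\mathbb R^2)}.$$
Thus $\alpha(t)$ is the $\dot H^1\times L^2$ distance from $(\phi,\phi_t)(t)$ to the radial pairs. Following Sterbenz and Tataru, we say that $\phi$ *scatters* if its norm in their space $S$ (see §2) is finite.

### Previous results

* Classical radial wave maps are global and decay. This is due to Christodoulou and Tahvildar-Zadeh [CT1, CT2] under a convexity condition on the target, and to Struwe [S2] and Nahas [N] for all compact targets.
* Krieger [K] proved that a classical radial wave map into $\mathbb H^2$ is stable under perturbations small in $H^{1+\mu}\times H^\mu$, $\mu>0$. The admissible size depends on the solution and on $\mu$. He asked whether large radial wave maps into $S^2$ can be made to blow up by arbitrarily small perturbations of this kind. For stability of large dispersive solutions in stronger norms, see Sideris [Si] and Wong [W].
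* For hyperbolic targets, all data are now known to scatter, with bounds depending only on the energy (Krieger–Schlag [KS], Tao [T2]). For compact targets, scattering holds below the least energy of a nonconstant harmonic sphere (Sterbenz–Tataru [ST1, ST2]). For degree-zero maps into closed orientable surfaces it holds below twice that energy (Lawrie–Oh [LO]). Large data into $S^2$ can blow up [RS].
* Chiodaroli, Krieger and Lührmann [CKL] bounded a radial scattering norm in terms of the energy, for exactly radial maps into round spheres.

### New results

**Theorem 1.** *For every compact $N$ and every $E<\infty$ there are $\varepsilon>0$ and $C<\infty$, depending only on $N$ and $E$, with the following property. Classical data with energy at most $E$ and $\alpha(0)\le\varepsilon$ generate a global classical wave map, and*
$$\|\phi\|_{S[\mathbb R]}\le C,\qquad \sup_{t\in\mathbb R}\alpha(t)\le C\alpha(0).$$

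**Theorem 2.** *Let $\psi$ be a classical radial wave map into a compact $N$. There are $\varepsilon_\psi,C_\psi>0$ such that classical data with*
$$d:=\|\phi(0)-\psi(0)\|_{H^1}+\|\phi_t(0)-\psi_t(0)\|_{L^2}\le\varepsilon_\psi$$
*generate a global scattering wave map satisfying $\sup_t\|\partial(\phi-\psi)(t)\|_{L^2}\le C_\psi d$.*

Theorem 1 is the main result. It holds at all energies, for targets where blow-up occurs, and its hypothesis is scale invariant. Its constants do not depend on the support or the higher derivatives of the data. To my knowledge, no such uniform neighbourhood of the radial class was known at large energies for any target containing a harmonic sphere. Even the case $\alpha(0)=0$ extends the energy-dependent bounds of [CKL] from round spheres to all compact targets.

Theorem 2 is the endpoint $\mu=0$ of Krieger's theorem, for every compact target, and it answers his question in the negative. The target $\mathbb H^2$ is included by passing to a compact quotient. Closeness is then measured in an embedding of the quotient, rather than in the Coulomb gauge.

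The regularity is optimal for $S^2$. By [RS] and finite speed of propagation, some classical data blow up. Insert a highly concentrated copy of them in a region where the data of $\psi$ are constant. This perturbation causes blow-up and is arbitrarily small in $H^s\times H^{s-1}$ for any fixed $s<1$.

### Method

We do not compare $\phi$ with a fixed radial solution. We write $\phi=p+w$ with $p=\Pi(\bar\phi)$. The map $p$ solves the radial equation with a forcing term, and §3 bounds it in terms of the energy alone. Energy and Morawetz identities control $w$ (§§4–5). The remaining high-order error is absorbed using one Strichartz norm, supplied by [ST1].

The null transport equations for radial maps come from [CT1]. Testing in a radially parallel frame follows [S2], and the cutting and pasting of data follows [ST2]. Section 7 uses Struwe's relative energy method [S1] and Alinhac's ghost weight [A].

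Until §7, implicit constants depend only on $N$ and $E$.

## 2. Quoted results and a localization lemma

We use local existence, finite speed of propagation, and the following results. The $P_n$ are the spatial Littlewood–Paley projections.

**(Q1)** ([T1, Ta]; see [ST1, Theorem 1.1].) Classical data of sufficiently small energy generate global classical solutions.

**(Q2)** ([ST1, §§2 and 5].) The space $S[I]$ is an algebra, with
$$\|f\|_{S[I]}^2=\|f\|_{L^\infty}^2+\sum_n\|P_nf\|_{S[I]}^2.$$
If $I$ is divided into consecutive intervals $I_i$, then $\|f\|_{S[I]}\lesssim\sum_i\|f\|_{S[I_i]}$. For $t_0\in I$,
$$\|\partial P_nf\|_{L^\infty L^2}+2^{n/6}\|P_nf\|_{L^6L^\infty}\lesssim\|P_nf\|_{S[I]}\lesssim\|\partial P_nf(t_0)\|_{L^2}+\|\Box P_nf\|_{L^1L^2}.$$

**(Q3)** ([ST1, Theorem 1.3].) There is $\epsilon_0(E)>0$ such that every wave map on an interval $I$ with energy at most $E$ and $\sup_n\|P_n\phi\|_{L^\infty(I\times\mathbb R^2)}\le\epsilon_0(E)$ satisfies $\|\phi\|_{S[I]}\lesssim1$.

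**(Q4)** ([S2].) Classical radial data generate global classical solutions.

**(Q5)** ([CT2]; [N, Theorem 2.2], whose hypothesis is verified for all compact targets in §3 there.) A classical radial wave map satisfies, for $t\ge0$,
$$|(\partial_t+\partial_r)\psi|\le \frac{C_\psi}{(1+t+r)^{3/2}},\qquad |(\partial_t-\partial_r)\psi|\le \frac{C_\psi}{(1+t+r)^{1/2}(1+|t-r|)}.$$
This is used only for Theorem 2.

**Lemma 3.** *Let $U=\{R_1<|x-x_0|<R_2\}$ and $U^*=\{R_1/2<|x-x_0|<2R_2\}$. We allow $R_2=\infty$, and $R_1=0$ means a ball. If classical data have energy at most $\epsilon\ll1$ on $U^*$, then they agree on $U$ with classical data of total energy $O(\epsilon)$.*

*Proof.* If $R_2<\infty$, choose a circle of radius $s\in(R_2,2R_2)$ on which $\int|\partial_\theta\phi|^2d\theta\lesssim\epsilon$. Its image lies within $O(\epsilon^{1/2})$ of a point $y\in N$. Interpolate linearly from these values to the constant $y$ at radius $2s$, and apply $\Pi$. If $R_1>0$, do the same inside a circle of radius in $(R_1/2,R_1)$. This costs energy $O(\epsilon)$. Mollify near the seams and project again. Finally, cut off the velocity inside the region where the map is unchanged. ∎

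**Lemma 4.** *There are $\eta>0$ and $M\ge1$, depending on $N$ and $E$, with the following property. Let $\phi$ be a classical wave map on $I=[t_0,t_1]$ with energy at most $E$. Suppose that $\alpha(t_0)\le\eta$ and*
$$s^{-1}\int_{B(x,s)}|\nabla\phi(t)|\le\eta\qquad\text{whenever } t\in I,\ B(x,s)\subset B(0,M|I|).$$
*Then $\|\phi\|_{S[I]}\lesssim1$.*

*Proof.* Measure lengths in units of $|I|$. Choose $\epsilon$ small, and then $\delta$ and $\eta$ with $\delta E+\eta^2\ll\epsilon$.

We construct a partition of unity with $O(1)$ time-independent members $\chi$, each satisfying $\|\chi\|_\infty+\|\nabla\chi\|_2+\|\Delta\chi\|_2\lesssim1$. On each $I\times\operatorname{supp}\chi$, the map $\phi$ will agree with a wave map of bounded $S[I]$ norm. By (Q2), this proves the lemma.

*The inner piece.* By pigeonholing, there is $R=2^{j_0}$ with $10/\delta\le R\lesssim1$ such that the energy at time $t_0$ in $\{R<|x|<16R\}$ is at most $\epsilon$. Lemma 3 and (Q1) give a wave map $\phi'$ of energy $O(\epsilon)$ that agrees with $\phi$ on $I\times\{3R<|x|<7R\}$. Set $\tilde\phi=\phi$ for $|x|\le4R$ and $\tilde\phi=\phi'$ elsewhere. This is a classical wave map of energy at most $E+1$.

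Take $M$ to be $12$ times the upper bound for $R$. Then every ball satisfies $s^{-1}\int_{B(x,s)}|\nabla\tilde\phi|\lesssim\eta+\epsilon^{1/2}$. Since $P_n\tilde\phi=2^n\Psi(2^n\cdot)*\nabla\tilde\phi$ for a Schwartz function $\Psi$, we get $\|P_n\tilde\phi\|_\infty\lesssim\eta+\epsilon^{1/2}$. So (Q3) applies to $\tilde\phi$. We use it with a cutoff equal to $1$ on $B(0,R)$ and supported in $B(0,2R)$.

*The outer pieces.* Complete this cutoff to a dyadic partition of unity by functions $\chi_j$, $j>j_0$, supported in $2^{j-1}\le|x|\le2^{j+1}$. Let $E_j$ be the energy at time $t_0$ in $2^{j-3}<|x|<2^{j+3}$. As $\sum E_j\le6E$, the indices $j>j_0$ split into $O(1)$ consecutive blocks, each of which has $\sum E_j\le\epsilon$ or is a singleton.

For a block of the first kind, use the cutoff $\sum\chi_j$ and apply Lemma 3, (Q1) and (Q3). For a singleton, split $\chi_j$ into $O(\delta^{-2})$ bumps supported in balls of radius $\delta2^j\ge1$. Since $\bar\phi$ is radial, the energy of $\phi$ in the fourfold dilate of such a ball is $O(\delta E+\eta^2)\le\epsilon$. The same three results apply. ∎

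## 3. Radial maps with a forcing term

Let $p:\mathbb R^{1+2}\to N$ be radial and $C^1$, and smooth on each of the regions $t\le0$, $0\le t\le T$, $t\ge T$. Assume that $\partial p$ has compact support on bounded time intervals. From now on, $\iint$ denotes integration with respect to $dt\,dr$, $r>0$. Put $L=\partial_t+\partial_r$, $\underline L=\partial_t-\partial_r$, and
$$a=r^{1/2}\underline Lp,\qquad b=r^{1/2}Lp,\qquad \rho^2=|a|^2+|b|^2,\qquad F=r^{1/2}Q(p)\Box p,$$
$$F_\pm(s)=\int_0^\infty|F(s\pm r,r)|\,dr.$$
With the covariant derivative $D=Q(p)\partial$, direct computation gives
$$D_La=\frac b{2r}+F,\qquad D_{\underline L}b=-\frac a{2r}+F,\tag{1}$$
and hence
$$L|a|^2=\frac{a\cdot b}r+2a\cdot F,\qquad \underline L|b|^2=-\frac{a\cdot b}r+2b\cdot F.\tag{2}$$
Assume that
$$\int\rho^2(0,r)\,dr+\iint\rho|F|\lesssim1.\tag{3}$$
The sum of the identities (2) is the energy identity. It gives, for all $s$,
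$$\int\rho^2(s,r)\,dr+\int|b|^2(s+r,r)\,dr+\int|a|^2(s-r,r)\,dr\lesssim1.\tag{4}$$

**Proposition 5.** *Assume (3) and $\|F_\pm\|_{L^2}\lesssim1$. There are nonnegative functions $k(s)$ and $H(t,r)$ with the following properties.*

*(a) We have $\|k\|_{L^2}\lesssim1$ and*
$$|a|\lesssim k(t-r)+H,\qquad |b|\lesssim k(t+r)+H,\qquad \int_{t-r}^{t+r}k\le2rH(t,r).$$

*(b) If $|t'-t|\le Mr$ and $r'\ge r/M$, then $H(t',r')\lesssim_MH(t,r)$. Moreover, $rH^2\lesssim1$ and $\sup_t\int H(t,r)^2dr\lesssim1$.*

*(c) For each $\eta>0$ there is $\lambda\ge0$ with $\|\lambda\|_{L^1(\mathbb R)}\lesssim_\eta1$ such that*
$$r^{1/2}H(t,r)>\eta\quad\Longrightarrow\quad\lambda\ge1/r\ \text{ on }[t-r,t+r].$$

*Proof.* **Step 1: proof of (a).** By (1) and (4), the limits
$$f(s)=\lim_{r\to\infty}|a|(s+r,r),\qquad g(s)=\lim_{r\to\infty}|b|(s-r,r)$$
exist for almost every $s$. By Fatou's lemma, their $L^2$ norms are $O(1)$. Define $k=f+g+F_++F_-$ and
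$$H(t,r)=\iint\frac{\rho(t',r')\,dt'dr'}{(r+r'+|t-t'|)^2}+\int\frac{k(s)\,ds}{r+|t-s|}.$$
Integrating (1) along an outgoing ray and using (4) gives
$$|a(t,r)|\le k(t-r)+\int_0^\infty\frac{|b|(t+h,r+h)}{2(r+h)}\,dh\le k(t-r)+Cr^{-1/2}.\tag{5}$$
Next integrate the equation for $b$ from $(t-s,r+s)$ to $(t,r)$, and average over $0<s<r$. This gives
$$|b(t,r)|\le k(t+r)+\frac2r\int_0^r\rho(t-s,r+s)\,ds.$$
Insert this in the integral in (5), and change variables to $(t',r')=(t+h-s,\,r+h+s)$. Since $r+r'+|t-t'|\le4(r+h)$, that integral is $O(H)$. The bound for $b$ follows by time reversal. The last claim in (a) and the first claim in (b) are immediate from the definition of $H$.

**Step 2: Morawetz estimates and (b).** We work at the vertex $(0,0)$. Everything is invariant under time translation. In the cone $0<r<t$, put
$$\zeta=\Big(\frac{t-r}{t+r}\Big)^{1/2},\qquad \Theta=\Big(\frac{1-\zeta}{1+\zeta}\Big)^{3/2}\approx(r/t)^{3/2}.$$
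Then $L\Theta=3\Theta\zeta/(2r)$ and $\underline L\Theta=-3\Theta/(2\zeta r)$. By (2),
$$L(\Theta|a|^2)-\underline L(\Theta|b|^2)=\frac\Theta r\Big[\tfrac32\big(\zeta|a|^2+\zeta^{-1}|b|^2\big)+2a\cdot b\Big]+2\Theta(a-b)\cdot F.$$
The bracket is at least $\frac12(\zeta|a|^2+\zeta^{-1}|b|^2)$. Integrate over a truncated cone. The boundary terms are bounded by (4), so
$$\iint_{0<r<t}\Big(\frac rt\Big)^{1/2}\Big[\Big(1-\frac rt\Big)^{1/2}|a|^2+|b|^2\Big]\frac1t\lesssim1.\tag{6}$$

Outside the cone, use $W=(1-t/r)_+^{1/2}$ for $t\ge0$. Both $LW$ and $\underline LW$ are at most $-W/(2r)$. Multiplying the energy identity by $W$ gives, for $t_1\ge0$,
$$\iint_{t>t_1}\frac{W\rho^2}r\lesssim\int (W\rho^2)(t_1,r)\,dr+\iint_{t>t_1}\rho|F|.\tag{7}$$
Together with their time reversals, (6) and (7) yield
$$\iint\frac{\varpi\rho^2}{|t|+r}\lesssim1,\qquad \varpi=\frac{r^{1/2}\big||t|-r\big|^{1/2}}{|t|+r}.$$
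Let $\Omega_j=\{2^j\le|t|+r<2^{j+1}\}$ and
$$\beta_j=2^{-3j/2}\iint_{\Omega_j}\rho+2^{-j/2}\int_{2^j\le|s|<2^{j+1}}k.$$
Since $\iint_{\Omega_j}\varpi^{-1}\lesssim4^j$, Cauchy–Schwarz gives $\sum\beta_j^2\lesssim1$. Also,
$$r^{1/2}H(0,r)\lesssim\sum_j\min(r/2^j,2^j/r)^{1/2}\beta_j.\tag{8}$$
Young's inequality now proves (b).

**Step 3: energy does not stay near the axis.** Write $\ell(r)=\log(1/r)$. We claim that for every bounded interval $J$ and $0<\delta<1/8$,
$$\frac1{|J|}\int_J\int_0^{\delta|J|}\rho^2\,dr\,dt\lesssim\ell(\delta)^{-1/2}.\tag{9}$$
By scaling, take $|J|=1$. From (2),
$$\partial_t\big(r(|a|^2-|b|^2)\big)+\partial_r(r\rho^2)=4r|p_t|^2+2r(a-b)\cdot F.$$
Multiply by $\ell$ and integrate over $J\times(0,1)$. This shows that
$$K(t):=\int_0^1\ell\,|p_t|^2r\,dr\quad\text{satisfies}\quad\int_JK\lesssim1,$$
which proves the kinetic part of (9).

Let $\chi(r)$ be a cutoff equal to $1$ on $[0,\delta]$, vanishing for $r\ge2\delta$, with $|\chi'|\lesssim1/\delta$. Define a tangent field $\xi$ along $p$ by $D_r\xi=\chi p_r$ and $\xi=0$ for $r\ge2\delta$. By Cauchy–Schwarz, $|\xi|\lesssim\ell^{1/2}$ for $r<2\delta$. The field $Z=D_t\xi-\chi p_t$ satisfies $D_rZ=\mathrm{Rm}(p_r,p_t)\xi-\chi'p_t$, where $\mathrm{Rm}$ is the curvature tensor of $N$. Therefore
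$$|Z(r)|\lesssim\int_r^{2\delta}\big(\ell^{1/2}|p_r|+|\chi'|\big)|p_t|\,dr'.$$
We have $\int_0^{r'}|p_t|r\,dr\le r'\ell(r')^{-1/2}K^{1/2}$. Fubini and Cauchy–Schwarz then give
$$\int|p_t||Z|\,r\,dr\lesssim K^{1/2}\int_0^{2\delta}(|p_r|+|\chi'|)|p_t|\,r\,dr\lesssim K\,\ell(\delta)^{-1/2}.$$
Pair the equation $D_tp_t-r^{-1}D_r(rp_r)=r^{-1/2}F$ with $r\xi$ and integrate over $J\times(0,1)$:
$$\iint\chi|p_r|^2r=\iint\big(\chi|p_t|^2+p_t\cdot Z\big)r-\Big[\int p_t\cdot\xi\,r\,dr\Big]_{\partial J}+\iint r^{1/2}F\cdot\xi.$$
The last two terms are $O((\delta\ell(\delta))^{1/2})$, because $\iint_{J\times(0,1)}|F|\lesssim\|F_+\|_2$. This proves (9).

**Step 4: concentrated energy is radiated.** Define a measure of mass $O(1)$ on $\mathbb R$ by
$$d\mu=\Big(k(s)^2+\int(\rho|F|)(s,r)\,dr\Big)ds.$$
We claim that for every $\eta>0$ there is $M$ such that
$$\int_0^R\rho^2(t_1,r)\,dr\ge\eta\quad\Longrightarrow\quad\mu([t_1-MR,t_1+MR])\gtrsim\eta.\tag{10}$$
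Translate time so that $t_1=R$. Fix a small $\delta$ and an integer $n\ge\delta^{-2}$. On one of the intervals $[2^iR,2^{i+1}R]$, $0\le i<n$, the integral in (6) is $O(1/n)$. Combining this with (9) on that interval, we find $t\in[R,2^nR]$ with
$$\int_0^t|b|^2(t,r)\,dr+\int_0^{(1-\delta)t}|a|^2(t,r)\,dr\lesssim\ell(\delta)^{-1/2}.$$
By (5), $\int_{(1-\delta)t}^t|a|^2dr\lesssim\int_0^tk^2+\delta$. The energy in the cone $r<t$ is nondecreasing, up to the contribution of $F$. Hence $\eta\lesssim\ell(\delta)^{-1/2}+\mu([0,2^nR])$. Taking $\delta$ small proves (10).

**Step 5: proof of (c).** Let $\mathcal B_\eta=\{r^{1/2}H>\eta\}$, and let $(t,r)\in\mathcal B_\eta$. Apply (8) at the vertex $(t,0)$. Since $\beta_j\lesssim1$, there is $j$ with $2^j\lesssim_\eta r$ and $\beta_j\gtrsim\eta$. Put $R=2^{j+1}$. By Cauchy–Schwarz, either $\int_{t-R}^{t+R}k^2\gtrsim\eta^2$, or $\int_0^R\rho^2(t_1,r')\,dr'\gtrsim\eta^2$ for some $t_1$ with $|t_1-t|\le R$.

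In both cases, by (10), $\mu([t-Mr,t+Mr])\gtrsim\eta^2$ for some $M=M(\eta)$. Using (b), we obtain
$$\iint_{\mathcal B_\eta}\frac1{r^2}\lesssim_\eta\iint H(t,r)^2\,\frac{\mu([t-Mr,t+Mr])}{r}\lesssim_\eta\int\!\!\int H(s,r)^2\,dr\,d\mu(s)\lesssim1.$$
By (b) again, $(t,r)\in\mathcal B_\eta$ implies $[t-r,t+r]\times[r,2r]\subset\mathcal B_{\eta/C}$. So $\lambda(t)=2\int 1_{\mathcal B_{\eta/C}}(t,r)\,r^{-2}dr$ has the required properties. ∎

## 4. Splitting off the radial part

Let $\phi$ be a classical wave map on $[0,T]$, with energy at most $E$ and with $\sup_t\alpha(t)$ small. Write $\|f\|=\langle|f|^2\rangle^{1/2}$, which is a function of $(t,r)$. By Poincaré's inequality on circles,
$$\sup_r\|\phi-\bar\phi\|^2\le2\int\|\partial_\theta\phi\|\,\|\partial_r(\phi-\bar\phi)\|\,dr\lesssim\alpha(t)^2.$$
So we may define the smooth maps
$$p=\Pi(\bar\phi),\qquad w=\phi-p,\qquad\nu=\langle w\rangle=\bar\phi-p\perp T_pN.$$
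We have $|\partial p|\lesssim\|\partial\phi\|$, and $w$ vanishes on the axis. Since $|\nu|=\operatorname{dist}(\bar\phi,N)$, we also have $|w|\le2|\phi-\bar\phi|$ pointwise.

The normal component of a chord of $N$, at either endpoint, is quadratically small. Thus $|\nu|\lesssim\|w\|^2$. Together with $\|w\|^2\le|\nu|^2+\|\partial_\theta w\|^2$, this gives $\|w\|^2\le2\|\partial_\theta w\|^2$.

Define $a,b,\rho,F$ from $p$ as in §3, and set
$$e_+=\|L(r^{1/2}w)\|^2,\qquad e_-=\|\underline L(r^{1/2}w)\|^2,$$
$$V=v^2=\frac{\|\partial_\theta w\|^2-\frac14\|w\|^2}r,\qquad e=e_++e_-+V.$$
Then
$$\|w\|^2\lesssim\|\partial_\theta w\|^2\approx rV,\quad r\|Lw\|^2\lesssim e_++V,\quad r\|\underline Lw\|^2\lesssim e_-+V,\quad e\approx r\|\partial w\|^2.$$
We have $r^{1/2}\Box w=\big(L\underline L-r^{-2}(\partial_\theta^2+\frac14)\big)(r^{1/2}w)$. Pairing with $2L(r^{1/2}w)$ and $2\underline L(r^{1/2}w)$ gives
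$$\underline Le_++LV=S_+-\frac{2V}r,\qquad Le_-+\underline LV=S_-+\frac{2V}r,\tag{11}$$
where $S_\pm=2r\langle\Box w\cdot(\partial_t\pm\partial_r)w\rangle\pm\langle\Box w\cdot w\rangle$.

To measure the errors, put $\omega=\sup_\theta|w|$ and
$$y_+^2=e_++V+\|w\|^2|b|^2,\qquad y_-^2=e_-+V+\|w\|^2|a|^2,$$
$$q=|a|y_++|b|y_-,\qquad c=\omega\,(e/r)^{1/2},\qquad\sigma=\rho vq+qc+c^2.$$
Note that $v\le\min(y_+,y_-)$ and $\rho\min(y_+,y_-)\le q$. In particular $\sigma\lesssim q^2+c^2$.

**Lemma 6.** *We have*
$$|F|\lesssim\min(y_+,y_-)(q+c),\qquad\rho|F|+|S_+|+|S_-|\lesssim\sigma,\qquad\int e(0,r)\,dr\lesssim\alpha(0)^2.$$

*Proof.* Write $Q=Q(p)$, and let $X\in\{L,\underline L\}$. Since $Q\nu=0$ and $X\phi\in T_\phi N$,
$$QX\nu=-(XQ)\nu,\qquad(1-Q)X\nu=\langle(Q(\phi)-Q)X\phi\rangle.\tag{12}$$
Thus $|X\nu|\lesssim\|w\|\|X\phi\|\lesssim\alpha(t)\|X\phi\|$. As $w=(\phi-\bar\phi)+\nu$, the last claim follows.

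By Taylor expansion and $|\nu|\lesssim\|w\|^2$, we have $\langle Q(\phi)-Q\rangle=O(\|w\|^2)$. Hence (12) also gives $|X\nu|\lesssim\|w\|^2|Xp|+\|w\|\|Xw\|$, and so
$$|L\nu|\lesssim vy_+,\qquad|\underline L\nu|\lesssim vy_-.\tag{13}$$

Let $\Gamma=vq+c\min(y_+,y_-)$. It suffices to prove $|F|\lesssim\Gamma$ and $|S_\pm|\lesssim\rho\Gamma+c^2$. The wave map equation reads
$$\Box\phi=A(\phi)(Lp+Lw,\underline Lp+\underline Lw)-r^{-2}A(\phi)(\partial_\theta w,\partial_\theta w).$$
Since $QA(p)=0$, we have $QA(\phi)=O(|w|)$ and $\langle QA(\phi)\rangle=O(\|w\|^2)$. Therefore
$$|Q\langle\Box\phi\rangle|\lesssim\|w\|^2|Lp||\underline Lp|+\|w\|\big(\|Lw\||\underline Lp|+|Lp|\|\underline Lw\|\big)+\omega\Big(\|Lw\|\|\underline Lw\|+\frac Vr\Big)\lesssim r^{-1/2}\Gamma.$$
Next, $\Box p=r^{-1/2}F+A(p)(Lp,\underline Lp)$. Expanding $\Box(Q\nu)=0$ and using (13) gives
$$|Q\Box\nu|\lesssim|\nu|\big(r^{-1/2}|F|+|Lp||\underline Lp|\big)+|Lp||\underline L\nu|+|\underline Lp||L\nu|\lesssim r^{-1/2}(|\nu||F|+\Gamma).$$
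Since $\langle\Box\phi\rangle=\Box p+\Box\nu$ and $\nu$ is small, we conclude that $|F|\lesssim\Gamma$.

Using $\Box\phi\cdot X\phi=0$, we get
$$\langle\Box w\cdot Xw\rangle=-Q\langle\Box\phi\rangle\cdot Xp-r^{-1/2}F\cdot QX\nu-A(p)(Lp,\underline Lp)\cdot X\nu.$$
By (12) and (13), $r|\langle\Box w\cdot Xw\rangle|\lesssim\rho\Gamma+|a||b||X\nu|\lesssim\rho\Gamma$.

Finally, $\langle\Box w\cdot w\rangle=\langle\Box\phi\cdot w\rangle-A(p)(Lp,\underline Lp)\cdot\nu$. The vector $\Box\phi$ is normal at $\phi$, so
$$|\langle\Box w\cdot w\rangle|\lesssim\langle|w|^2|\partial\phi|^2\rangle+\|w\|^2|\partial p|^2\lesssim V\rho^2+c^2\le\rho\Gamma+c^2.\qquad∎$$

## 5. Estimates for the non-radial part

A *past domain* is a set $\mathcal D=\{(t,r):0\le t\le\tau(r)\}$, where $\tau:[0,\infty)\to[0,T]$ is $1$-Lipschitz. Put
$$Y(\mathcal D)=\alpha(0)^2+\iint_{\mathcal D}\sigma.$$

**Lemma 7.** *Let $\mathcal D$ be a past domain. Uniformly in $s$,*
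$$\int_{\mathcal D\cap\{t=s\}}e\,dr+\sum_\pm\int_{\mathcal D\cap\{t=s\pm r\}}(e_\pm+V)\,dr+\iint_{\mathcal D}\frac Vr+\sup_{\mathcal D}\|w\|^2\lesssim Y(\mathcal D).\tag{14}$$
*Moreover, for every weight $G\ge0$ on $[0,T]\times(0,\infty)$,*
$$\iint_{\mathcal D}Ge\lesssim[G]\,Y(\mathcal D),\qquad[G]:=\sup_s\sum_{j\in\mathbb Z}\int_{|t-s|\le2^{j+2}}\ \sup_{2^j\le r\le2^{j+1}}G(t,r)\,dt.\tag{15}$$

*Proof.* The left sides of (11) are the divergences of $J_+=e_+\underline L+VL$ and $J_-=e_-L+V\underline L$. These currents vanish on the axis. Their flux densities through the graph of $\tau$ are
$$(1\pm\tau')e_\pm+(1\mp\tau')V\ge0.$$
By Lemma 6, the divergence theorem for $J_+$ bounds $\iint_{\mathcal D}V/r$ by $CY(\mathcal D)$. For $J_++J_-$, it bounds both fluxes through the graph.

Replacing $\tau$ by $\min(\tau,s)$ or by $\min(\tau,(s\pm r)_+)$ gives the first two terms of (14). For the last term, integrate $|L\|w\|^2|\lesssim e_++V$ backwards along an outgoing ray. The ray stays in $\mathcal D$ until it reaches either the axis, where $w=0$, or the line $t=0$, where $\|w\|\lesssim\alpha(0)$.

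For (15), let $\mathfrak m$ be the sum of the following measures on $\mathbb R$:

* a point mass $\alpha(0)^2$ at $0$;
* the push-forward by $t$ of $1_{\mathcal D}(\sigma+V/r)\,dt\,dr$;
* the push-forward by $t$ of the flux of $J_+$ through the graph of $\tau$.

Its total mass is $O(Y(\mathcal D))$. We claim that for almost every $t$ and every $R$,
$$\int_0^R(1_{\mathcal D}e)(t,r)\,dr\lesssim\mathfrak m([t-2R,t+2R]).\tag{16}$$
Let $\chi$ be a cutoff equal to $1$ on $[-1,\infty)$ and to $0$ on $(-\infty,-2]$. Apply the divergence theorem to
$$\chi\Big(\frac{t'-r-t}R\Big)J_-\ \text{ on }\mathcal D\cap\{t'\le t\},\qquad\chi\Big(\frac{t-t'-r}R\Big)J_+\ \text{ on }\mathcal D\cap\{t'\ge t\}.$$
Both are supported in $|t'-t|\le2R$, $r\le2R$. The first cutoff is annihilated by $L$ and the second by $\underline L$. So their derivatives contribute only $O(V/R)=O(V/r)$.

In the first case, the flux through the graph has a favourable sign, and the initial term vanishes unless $t\le2R$. In the second case, the flux through the graph is part of $\mathfrak m$. This proves (16). Taking $R=2^{j+1}$, summing in $j$ and using Fubini gives (15). ∎

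## 6. Proof of Theorem 1

**Proposition 8.** *There is $\gamma=\gamma(N,E)>0$ with the following property. Suppose that*
$$\sup_{[0,T]}\alpha\le\gamma,\qquad\int_0^T\!\!\int(q^2+c^2)\,dr\,dt\le\gamma^2.\tag{17}$$
*Then, with constants independent of $T$, we have $\|\phi\|_{S[0,T]}\lesssim1$ and*
$$\sup_{[0,T]}\|\partial w\|_{L^2}^2+\iint(q^2+c^2)+\iint\rho|F|+\|F_\pm\|_{L^2}\lesssim\alpha(0)^2.\tag{18}$$

*Proof.* The implicit constants below do not depend on $\gamma$, once it is small. By (17), $Y(\mathcal D)\lesssim\gamma^2$ for every past domain.

**Step 1: the radial part.** Using (Q4), extend $p$ to $t<0$ and $t>T$ as an exact radial wave map with matching data. Then $F=0$ outside $[0,T]$. Lemma 6 gives (3), and hence (4). Combining (4) and (14),
$$\int_{\mathcal D\cap\{t=s\pm r\}}y_\pm^2\,dr\lesssim Y(\mathcal D).\tag{19}$$
Let $\mathcal D_T$ be the whole slab $0\le t\le T$. Lemma 6 and Cauchy–Schwarz on each ray give
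$$\|F_\pm\|_2^2\lesssim Y(\mathcal D_T)\iint(q^2+c^2)\lesssim1.\tag{20}$$
So Proposition 5 applies.

**Step 2: the $S$ bound.** Take $\eta$ and $M$ from Lemma 4. Take $\lambda$ from Proposition 5(c), for a parameter $\eta'\ll\eta$. Divide $[0,T]$ into $O(1)$ intervals $I$ with $\int_I\lambda<1/M$.

Suppose $t\in I$ and $r\le M|I|$. If $r^{1/2}H(t,r)>\eta'$, then $\int_I\lambda\ge\min(r,|I|)/r\ge1/M$, which is false. So $r^{1/2}H(t,r)\le\eta'$. By Proposition 5(a),
$$\int_0^R\rho(t,r)\,dr\lesssim\eta'R^{1/2}\qquad(t\in I,\ R\le M|I|).$$
A circle of radius $r$ about the origin meets $B(x,s)$ in length $O(\min(r,s))$. Hence, if $R=|x|+s\le M|I|$,
$$s^{-1}\int_{B(x,s)}|\nabla\phi|\lesssim R^{-1/2}\int_0^R\rho\,dr+\|\nabla w\|_{L^2}\lesssim\eta'+\gamma.$$
For small $\gamma$, Lemma 4 applies on each $I$. By (Q2), $\|\phi\|_{S[0,T]}\lesssim1$.

**Step 3: $[\omega^2/r]$ is small.** Let $\mathcal A_j=\{2^j\le|x|\le2^{j+1}\}$ and $w'=\phi-\bar\phi$, so that $|w|\le2|w'|$. Fix an integer $h\ge2$. Let $K_j$ be convolution with a standard radial mollifier of radius $2^{j-h}$. By Cauchy–Schwarz and (14),
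$$\sum_j2^{-j}\int_0^T\|K_jw'\|_{L^\infty(\mathcal A_j)}^2dt\lesssim4^h\iint\frac{\|w\|^2}{r^2}\lesssim4^h\gamma^2.$$
Since $K_j$ commutes with rotations, (Q2) gives
$$\|(1-K_j)w'\|_{L^6L^\infty}\le2\|(1-K_j)\phi\|_{L^6L^\infty}\lesssim\sum_n\min(1,2^{n+j-h})\,2^{-n/6}\|P_n\phi\|_{S[0,T]}.$$
By Hölder's inequality in time,
$$\Big(2^{-j}\int_{|t-s|\le2^{j+2}}\|(1-K_j)w'\|_\infty^2\,dt\Big)^{1/2}\lesssim2^{-h/6}\sum_n2^{-|n+j-h|/6}\|P_n\phi\|_{S[0,T]}.$$
Square, sum in $j$, and use Step 2. We obtain
$$\kappa:=[\omega^2/r]\lesssim4^h\gamma^2+2^{-h/3}.$$
Thus $\kappa$ can be made as small as we wish, by choosing first $h$ and then $\gamma$. By (15),
$$\iint_{\mathcal D}c^2\lesssim\kappa\,Y(\mathcal D).\tag{21}$$

**Step 4: the bound for $q$.** Proposition 5 gives $\rho^2\lesssim k(t-r)^2+k(t+r)^2+1/r$. So (14) implies $\iint_{\mathcal D}V\rho^2\lesssim Y(\mathcal D)$. Since $H^2\|w\|^2\lesssim V$,
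$$q^2\lesssim k(t-r)^2y_+^2+k(t+r)^2y_-^2+H^2e+V\rho^2.$$
By Proposition 5(b), $[H^2]\lesssim\sup_s\int H(s,r)^2dr\lesssim1$. Hence (15) and (19) give
$$\iint_{\mathcal D}q^2\lesssim Y(\mathcal D).\tag{22}$$

**Step 5: induction in causal order.** Fix a small $\delta>0$, and now take $\lambda$ from Proposition 5(c) with parameter $\delta^{1/2}$. Since $rH^2\lesssim1$, we have $H^2\lesssim\delta/r+\lambda(t)$. Choose $-\infty=s_0<s_1<\dots<s_n=\infty$, with $n\lesssim_\delta1$, such that $\int_{I_i}(k^2+\lambda)\le\delta$ on each $I_i=(s_{i-1},s_i)$.

Let $\mathcal D_{ijl}$ be the past domain defined by
$$\tau(r)=\max\big(0,\min(s_i+r,\ s_j-r,\ s_l,\ T)\big),$$
and put $Y_{ijl}=Y(\mathcal D_{ijl})$. If an index is zero, then $Y_{ijl}=\alpha(0)^2$. Otherwise $\mathcal D_{ijl}$ contains the cell
$$\mathcal C=\{t-r\in I_i,\ t+r\in I_j,\ t\in I_l\cap[0,T]\}.$$
By (14),
$$\iint_{\mathcal C}V\rho^2\lesssim\iint_{\mathcal C}V\Big(k(t-r)^2+k(t+r)^2+\frac\delta r+\lambda(t)\Big)\lesssim\delta\,Y_{ijl}.$$
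With (21), (22) and Cauchy–Schwarz, this gives
$$\iint_{\mathcal C}\sigma\le C(\delta^{1/2}+\kappa^{1/2}+\kappa)\,Y_{ijl}\le\tfrac12Y_{ijl},$$
once $\delta$ and $\kappa$ are small in terms of $N$ and $E$.

The rest of $\mathcal D_{ijl}$ is covered by the three domains with one index lowered. Therefore
$$Y_{ijl}\le2\,(Y_{i-1,j,l}+Y_{i,j-1,l}+Y_{i,j,l-1}).$$
By induction, $Y(\mathcal D_T)=Y_{nnn}\le6^{3n}\alpha(0)^2$. Now (18) follows from Lemma 6, (14) and (20)–(22). ∎

*Proof of Theorem 1.* Since $p$ is radial, $\alpha(t)\le\|\partial w(t)\|_{L^2}$. If $\varepsilon\ll\gamma$, then (17) holds for small $T$, and (18) strictly improves it. By continuity, the conclusions of Proposition 8 hold for every $T$ less than the maximal time of existence $T_*$.

By (Q2),
$$\sum_n\sup_{0\le t<T_*}\|\partial P_n\phi(t)\|_{L^2}^2\lesssim1.\tag{23}$$
So the high-frequency tail of $\partial\phi$ is uniformly small in $L^2$, while the low frequencies are bounded in $L^\infty$ by Bernstein's inequality. Hence there is $s>0$ such that the energy in every ball of radius $s$ is small, at every time before $T_*$. Lemma 3, (Q1) and finite speed of propagation continue $\phi$ classically for a time $s/4$ from any such time. Thus $T_*=\infty$. Negative times are treated in the same way.

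It remains to pass from bounded intervals to $\mathbb R$. For each $n$, the function $\|P_n\phi(t)\|_\infty$ is Lipschitz and, by (Q2), belongs to $L^6(\mathbb R)$. It therefore tends to zero as $|t|\to\infty$. By (23) and Bernstein's inequality, the convergence is uniform in $n$. So (Q3) applies on two half-lines, and (Q2) gives $\|\phi\|_{S[\mathbb R]}\lesssim1$. ∎

## 7. Proof of Theorem 2

Constants may now depend on $\psi$. It suffices to treat $t\ge0$. Since $\alpha(0)\le d$, Theorem 1 applies for small $d$, and (18) holds on $[0,\infty)$ with right side $O(d^2)$.

Put $z=p-\psi$ and $\mathcal E(t)=\|\partial z(t)\|_{L^2}^2\lesssim1$. By (18), it suffices to prove $\mathcal E\lesssim d^2$. We have $|z|=|\Pi(\bar\phi)-\Pi(\psi)|\lesssim\|\phi-\psi\|$, so
$$\|z(0)\|_{L^2}^2+\mathcal E(0)\lesssim d^2.$$

Choose $R\ge1$ such that $\psi$ is constant for $r\ge\tau:=t+R$. For $r\le\tau$, put $u=1+\tau-r$. By (Q5),
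$$|L\psi|\lesssim\tau^{-3/2},\qquad|\partial\psi|\lesssim\tau^{-1/2}u^{-1}.$$

**The value on the cone $r=\tau$.** Let $g(t)=|z(t,\tau)|$ and $W(s,r)=(1-(s+R)/r)_+^{1/2}$. Estimate (7), with vertex at time $-R$, gives $\iint_{s>0}W\rho^2/r\lesssim d^2$. Integrate $p_t$ along the segment from $(0,\tau)$ to $(t,\tau)$, on which $\psi$ is constant. Since $\int_0^tW(s,\tau)^{-1}ds\le2\tau$, we get
$$g(t)^2\lesssim|z(0,\tau)|^2+\int_0^t(W\rho^2)(s,\tau)\,ds.$$
Hence
$$\int_0^\infty\frac{g(t)^2}\tau\,dt\lesssim d^2.\tag{24}$$
Integration in $r$ gives
$$|z(t,r)|^2\lesssim g^2+\mathcal E\log(\tau/r)\qquad(r\le\tau).\tag{25}$$

**The relative energy.** Put $A_p=A(p)(Lp,\underline Lp)$, $A_\psi=A(\psi)(L\psi,\underline L\psi)$ and $B=Q(p)-Q(\psi)=O(|z|)$. Since $A_p$ is normal at $p$ and $A_\psi$ is normal at $\psi$,
$$\Box z\cdot z_t=r^{-1/2}F\cdot z_t+(A_p-A_\psi)\cdot B\psi_t-A_\psi\cdot Bz_t.$$
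The last two terms vanish for $r\ge\tau$. They are bounded by a constant times
$$|z||\partial\psi||Lz|\big(|\partial\psi|+|\partial z|\big)+|z||\partial\psi||L\psi|\big(|\partial z|+|z||\partial\psi|\big).$$
Use the multiplier $2\Lambda z_t$, where $\Lambda=1+u^{-1/2}$ for $r\le\tau$ and $\Lambda=2$ otherwise. It produces the favourable term $\frac12\int_{r\le\tau}u^{-3/2}|Lz|^2dx$, which absorbs the factor $|Lz|$ above. Thus
$$\begin{aligned}\frac d{dt}\int\Lambda|\partial z|^2dx\lesssim{}&\int_{r\le\tau}\frac{|z|^2}{\tau u^{1/2}}\big(|\partial z|^2+|\partial\psi|^2\big)dx\\&+\tau^{-3/2}\Big(\mathcal E+\int|z|^2|\partial\psi|^2dx\Big)+\int|F|\,r^{1/2}|z_t|\,dr.\end{aligned}$$

We estimate these terms in turn. Using (25) for $r\ge\tau/2$, and $|z|\lesssim1$ for $r\le\tau/2$, we have
$$\frac{|z|^2}{\tau u^{1/2}}\lesssim\frac{g^2}\tau+\tau^{-3/2}.$$
From (25) and $r\log(\tau/r)\le u$,
$$\int\frac{|z|^2|\partial\psi|^2}{\tau u^{1/2}}\,dx\lesssim\frac{g^2}\tau+\frac{\mathcal E}{\tau^2},\qquad\int|z|^2|\partial\psi|^2dx\lesssim g^2+\mathcal E.$$
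Finally, $r^{1/2}|z_t|\lesssim\rho+u^{-1}1_{r\le\tau}$, and the last function is a square-integrable function of $t-r$. So by (18),
$$\iint|F|\,r^{1/2}|z_t|\lesssim\iint\rho|F|+\|F_+\|_2\lesssim d^2.$$
Integrating in time and using (24), we obtain
$$\mathcal E(t)\lesssim d^2+\int_0^t\Big(\frac{g(s)^2}{s+R}+(s+R)^{-3/2}\Big)\mathcal E(s)\,ds.$$
The coefficient has integral $O(1)$, by (24). Gronwall's inequality gives $\mathcal E\lesssim d^2$. ∎
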